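# Symplectic hypersurfaces of projective space and simply connected non-Kähler symplectic Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every even dimension at least 8 we construct infinitely many homotopy types of closed, simply connected, monotone symplectic manifolds, none homotopy equivalent to a compact Kähler manifold. They come from new symplectic hypersurfaces of projective space. Every finitely presented group is the fundamental group of a symplectic hypersurface of $\mathbb{CP}^3$. For every $n\ge3$, there are infinitely many pairwise non-isotopic symplectic hypersurfaces of degree 8 in $\mathbb{CP}^n$.

## 1. Introduction

Tehrani, McLean and Zinger [TMZ] show that normal crossings symplectic divisors carry line bundles and logarithmic tangent bundles whose Chern classes obey the formulas of algebraic geometry. How far does the analogy between symplectic and algebraic objects extend beyond characteristic classes? We study this in two central cases: divisors in projective space, and Fano manifolds.

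A *symplectic hypersurface* is a closed symplectic submanifold of real codimension two. We give $\mathbb P^n=\mathbb{CP}^n$ the Fubini–Study form in the hyperplane class $h$. A closed symplectic manifold is *monotone*, or *symplectic Fano*, if $c_1$ is a positive multiple of $[\omega]$.

### Previous results

Complex Fano manifolds are simply connected and form finitely many deformation types in each dimension [KMM]. Monotone symplectic 4-manifolds are Kähler, by work of Gromov, McDuff, Taubes and Ohta–Ono.

Non-Kähler monotone manifolds are known in real dimension at least 12. They come from Reznikov's twistor spaces of hyperbolic manifolds [Re], as observed by Fine and Panov [FP], and they have infinite fundamental group. Fine and Panov asked for the lowest dimension in which non-Kähler examples occur [FP, §1.5]. Dimensions 6, 8 and 10 are listed as open in [LP]; see [KSZ] for a recent account. To my knowledge, no simply connected non-Kähler example was known in any dimension.

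Symplectic curves of degree at most 17 in $\mathbb P^2$ are isotopic to algebraic curves [ST], and the symplectic isotopy conjecture predicts this in every degree. In $\mathbb P^3$, symplectic hypersurfaces of a fixed degree at most 3 are all diffeomorphic [Ob, Appendix]. Infinite families of homologous, non-isotopic symplectic hypersurfaces were known in other manifolds. Fintushel and Stern [FS] found them in dimension 4. Oba [Ob] found pairwise homotopy inequivalent ones in a blown-up $\mathbb P^2$-bundle over $S^2$, and in higher dimensions.

### New results

**Theorem A.** *For every $n\ge4$ and every odd $k\ge1$ there is a closed simply connected symplectic manifold $(X^n_k,\omega)$ of real dimension $2n$ with the following properties.*

1. *The class $[\omega]$ is integral, $c_1=(n-3)[\omega]$, and $b_2=1$. The Chern numbers are those of the double cover of $\mathbb P^n$ branched along a smooth algebraic octic.*
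2. *$H^n(X_k^n;\mathbb Z)$ has an element of order $k$.*
3. *For $n=4$, the Betti number $b_3(X^4_k)$ is odd.*

*Consequently, in every even dimension at least $8$ there are infinitely many homotopy types of simply connected monotone symplectic manifolds that are not homotopy equivalent to any compact Kähler manifold.*

This settles dimensions 8 and 10. It also shows that the boundedness of Fano manifolds fails symplectically, even for simply connected manifolds with $b_2=1$ and fixed Chern numbers. Dimension 6 is the only one left, and we do not decide it.

**Theorem B.** *Every finitely presented group is the fundamental group of a connected symplectic hypersurface of $\mathbb P^3$. For every $k\ge1$, the free product $\mathbb Z*\mathbb Z/k$ occurs in degree $8$.*

Smooth algebraic surfaces in $\mathbb P^3$ are simply connected. Theorem B strengthens Gompf's realization of finitely presented groups by symplectic 4-manifolds [Go].

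**Theorem C.** *For every $n\ge3$ there are infinitely many connected symplectic hypersurfaces of degree $8$ in $\mathbb P^n$ whose complements are pairwise homotopy inequivalent. No two are smoothly isotopic, and none is smoothly isotopic to a complex hypersurface. For $n\ne4$, the hypersurfaces themselves can be taken pairwise homotopy inequivalent.*

### Method and credit

Auroux found disconnected symplectic surfaces in $T^4$ dual to multiples of the symplectic class [Gi, Proposition 9]. We move a three-component version of his example into a quartic surface $D\subset\mathbb P^3$. Two copies of $D$ can then be made to meet along a disconnected curve. This normal crossings divisor has loops in its dual graph, and the loops survive smoothing.

We then kill chosen loops by an ambient torus surgery. It is a version of the braiding of Fintushel–Stern [FS], Auroux–Donaldson–Katzarkov [ADK] and Oba [Ob]. Finally, branched covers carry the resulting homology into monotone manifolds. We track it with the join argument of Sebastiani–Thom and Oka [Ok].

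The realization of arbitrary groups uses a theorem of Portilla Cuadrado and Salter, stated in §4.4. Theorems A and C do not depend on it.

## 2. Multisections of a normal bundle

Let $(E,\omega)$ be a symplectic vector space of dimension $2m$. Call a real-linear map $\lambda:E\to\mathbb C$ *positive* if $i\lambda\wedge\bar\lambda\wedge\omega^{m-1}$ is a positive multiple of $\omega^m$. Equivalently, $\lambda$ is nonzero and complex linear for some compatible complex structure.

Positivity is an open condition, invariant under multiplication by $\mathbb C^*$. If $E=E_1\oplus E_2$ is an $\omega$-orthogonal sum and $\lambda_j$ is positive on $E_j$, then $a\lambda_1+b\lambda_2$ is positive for every $(a,b)\in\mathbb C^2\setminus0$.

A *defining section* is a section of a complex line bundle whose derivative is positive at every zero. Its zero set is symplectic and dual to the first Chern class. Conversely, a symplectic hypersurface $V\subset M$ has a defining section $t$ of a line bundle $\mathcal O_M(V)$ [TMZ, Proposition 1.1 and §2.2]. On a given tubular neighbourhood, $\mathcal O_M(V)$ is the pullback of the normal bundle and $t(v)=v$.

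Let $\pi:N\to V$ be the normal bundle, regarded as a complex line bundle. Consider a polynomial
$$P(x,w)=w^d+a_1(x)w^{d-1}+\dots+a_d(x),\qquad w\in N_x,$$
where $a_j$ is a smooth section of $N^{\otimes j}$. Let $Z_P\subset N$ be its zero set, which is compact. At a multiple root, meaning a point where $P=\partial_wP=0$, the partial derivative $d_xP:T_xV\to N_x^{\otimes d}$ does not depend on a trivialization.

**Lemma 2.1.** *Suppose $d_xP$ is positive at every multiple root $(x,w)$. Choose a tubular neighbourhood of $V$ whose fibre is $\omega$-orthogonal to $V$ at each such $x$.*

*Then, for all small $\varepsilon>0$, the section $P(x,u/\varepsilon)$ of $\pi^*N^{\otimes d}$ is a defining section of $Z=\varepsilon Z_P$. Thus $Z$ is a symplectic hypersurface of $M$. It satisfies*
$$[Z]=d[V],\qquad [\omega|_Z]=\pi^*[\omega|_V],\qquad TZ\oplus\pi^*N^{\otimes d}\cong\pi^*(TV\oplus N).\tag{1}$$

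*Proof.* Suppose not. Then there are $\varepsilon_j\to0$ and $(x_j,w_j)\to(x,w)$ in $Z_P$ such that the derivative at $(x_j,\varepsilon_jw_j)$ is not positive. In a local trivialization this derivative is
$$\lambda_j=\varepsilon_j^{-1}\partial_wP(x_j,w_j)\,du+d_xP(x_j,w_j).$$
The points $(x_j,\varepsilon_jw_j)$ converge to $(x,0)$, where $du$ is positive.

If $\partial_wP(x,w)\neq0$, then $\varepsilon_j\lambda_j$ tends to a nonzero multiple of $du$.

Otherwise, divide $\lambda_j$ by $\max(1,|\varepsilon_j^{-1}\partial_wP(x_j,w_j)|)$. A subsequence converges to $a\,du+b\,d_xP(x,w)$ with $(a,b)\ne0$. This limit is positive, because $T_xV$ and $N_x$ are $\omega$-orthogonal.

Both cases contradict the openness of positivity.

By Sard's theorem, $P(x,\cdot)$ has $d$ simple roots for almost every $x$. So $\pi:Z\to V$ has degree $d$. The inclusion of $Z$ in $M$ is homotopic to $\pi$, and its normal bundle is $\pi^*N^{\otimes d}$. This gives (1). ∎

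In particular, the lemma applies to $w^d-s(x)$ for any defining section $s$ of $N^{\otimes d}$.

## 3. A disconnected curve on a quartic surface

Let $\Delta\subset\mathbb C$ be the closed unit disc.

**Proposition 3.1.** *There are a smooth quartic $D\subset\mathbb P^3$ and disjoint, closed, connected symplectic surfaces $\Sigma_1,\Sigma_2,\Sigma_3\subset D$ whose union $\Sigma$ is dual to $4h$. There is also an embedded region $U=S^1\times[-1,1]\times\Delta\subset D$, with coordinates $(\theta,r,z)$, such that:*

* *(a) $\iota_{\partial_\theta}\omega=-\kappa\,dr$ for a constant $\kappa>0$, and $\omega$ is positive on the discs $\{(\theta,r)\}\times\Delta$;*
* *(b) $\Sigma_i\cap U=\{z=z_i\}$ for distinct interior points $z_1,z_2,z_3\in\Delta$;*
* *(c) each $\Sigma_i\setminus U$ is connected.*

*The coordinates and property (b) extend slightly beyond $r=\pm1$.*

*Proof.* **Step 1: flat tori.** On $T^4=\mathbb R^4/\mathbb Z^4$, write $dy_{ij}=dy_i\wedge dy_j$ and put
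$$\Omega=(2\,dy_{12}+dy_{34})+(dy_{13}+dy_{42})+(dy_{14}+dy_{23}).$$
Its Pfaffian is $2+1+1=4$.

For each of the six displayed pairs $ij$, a *torus of type $ij$* is a set $\{y_i=a,\ y_j=b\}$. It is symplectic, and with its symplectic orientation it is dual to $dy_{ij}$. Two tori of the two different types in one bracket meet transversely and positively in one point.

Take two tori of type $12$, one torus of each other type, and the images of these seven under $y\mapsto-y$. Choose the fourteen constants so that they and their negatives are all distinct in $\mathbb R/\mathbb Z$. Two of these tori are then disjoint whenever their types share an index, and none contains a 2-torsion point.

Their union $G$ is invariant under $\pm1$ and dual to $2\Omega$. It has three connected components, one for each bracket. The fundamental group of each component surjects onto $\pi_1(T^4)$.

We impose one more condition. For one torus of each of the types $12$, $13$, $23$, choose both constants very close to $1/4$. Keep the other eight constants away from $\pm1/4$.

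**Step 2: a cover.** The form $\Omega$ is primitive with Pfaffian 4, so it has elementary divisors $(1,4)$. Take a basis $e_1,f_1,e_2,f_2$ of $\mathbb Z^4$ with $\Omega(e_1,f_1)=1$, $\Omega(e_2,f_2)=4$, and the two pairs orthogonal. Then $\Omega/4$ is unimodular on
$$\Lambda=\langle4e_1,f_1,e_2,f_2\rangle.$$
Put $A=\mathbb R^4/\Lambda$. The preimage $\widetilde G\subset A$ of $G$ still has exactly three components, by the surjectivity on $\pi_1$. Each component is invariant under $\pm1$ and avoids the 2-torsion subgroup $A[2]$.

**Step 3: the region $U$.** Translation in $y_4$ gives a free circle action on $A$, with
$$\iota_{\partial_{y_4}}\Omega=-dr,\qquad r=y_1-y_2+y_3-\tfrac14.$$
Let $B\subset T^3$ be a small ball centred at $(\frac14,\frac14,\frac14)$. Take a component of its preimage under $(y_1,y_2,y_3):A\to T^3$. This component has the form $S^1\times B$ and is disjoint from its negative.

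It meets $\widetilde G$ in $S^1$ times three disjoint segments, one from each component of $\widetilde G$. The segments are parallel to the three coordinate axes. They therefore cross the plane $r=0$ transversely, near the centre of $B$.

Take a disc in that plane containing the three crossing points. Flow it for a short time in both directions along a vector field that is tangent to the segments and on which $dr=1$. Rescale $r$ and orient the disc by $\Omega$. This gives a region $U$ satisfying (a) and (b), and containing no node of $\widetilde G$.

**Step 4: the Kummer quartic.** All unimodular symplectic lattices of rank four are isomorphic. We may therefore identify $(A,\Omega/4)$ with the Jacobian of a genus two curve, with the flat Kähler form of its principal polarization $\Theta$.

The system $|2\Theta|$ gives a map $\varphi:A\to\mathbb P^3$. It identifies $A/\pm1$ with a quartic $D_0$, whose sixteen nodes are the images of $A[2]$ [BL, Chapter 10]. The forms $\omega_0=\Omega/2$ and $\varphi^*\omega$ are cohomologous.

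Near a point of $A[2]$, in suitable linear holomorphic coordinates $\xi$, these two forms have even Kähler potentials
$$\psi_0=|\xi|^2,\qquad\psi_1=O(|\xi|^4).$$
The second estimate holds because $\varphi$ is even. For small $\delta>0$, a regularized maximum of $\psi_0$ and $\psi_1+\delta$ equals $\psi_1+\delta$ near $0$ and equals $\psi_0$ outside a small ball. It is strictly plurisubharmonic away from $0$.

We obtain a $\pm1$-invariant form $\omega_0'$ in the same class which is Kähler off $A[2]$. It equals $\varphi^*\omega$ near $A[2]$ and equals $\omega_0$ near $\widetilde G\cup\pm U$.

The difference $\omega_0'-\varphi^*\omega$ has an invariant primitive vanishing near $A[2]$. Convex combinations of the two forms are Kähler off $A[2]$. Moser's argument gives an equivariant isotopy, fixed near $A[2]$, carrying one form to the other. After this isotopy, $\varphi$ embeds a neighbourhood of $(\widetilde G\cup\pm U)/\pm1$ symplectically in the smooth part of $D_0$.

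**Step 5: smoothing.** Let $D_0^\circ$ be the complement in $D_0$ of small open balls about the nodes. Choose a pencil of quartics through $D_0$ with smooth general member. Symplectic parallel transport embeds the compact set $D_0^\circ$ in a nearby smooth member $D$, by a map close to the inclusion. The rest of $D$ lies in sixteen disjoint small balls of $\mathbb P^3$.

The image of $\widetilde G/\pm1$ is an immersed symplectic surface with positive transverse double points and three connected components. Resolve the double points by the usual local symplectic smoothing. This gives $\Sigma_1,\Sigma_2,\Sigma_3$.

The core circle of $\Sigma_i\cap U$ is essential in one of the flat tori. That torus embeds in $D$, because it is disjoint from its negative. It contains a circle that avoids the double points and crosses the core once. This proves (c).

Finally, consider $\mathrm{PD}[\Sigma]-4h\in H^2(D;\mathbb Q)$. It vanishes on $D_0^\circ$, since upstairs $2[\Omega]=4\varphi^*h$. It vanishes on the rest of $D$, where both terms vanish. The two parts meet along copies of $\mathbb{RP}^3$, so the class is zero by Mayer–Vietoris. As $H^2(D;\mathbb Z)$ is torsion free, $\Sigma$ is dual to $4h$ integrally. ∎

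## 4. Hypersurfaces of $\mathbb P^3$

Fix $d\ge2$. We construct hypersurfaces of degree $4d$ close to $D$.

Put $f_0=w^d-z^{3d}$. Let $\mathcal B$ be a small open ball about $f_0$ in the affine space
$$f_0+\operatorname{span}_{\mathbb C}\{w^az^b:\ 0\le a<d,\ 0\le b<3d\}.$$
This space contains a miniversal deformation of the singularity $f_0$. We take $\mathcal B$ so small that its members have only simple roots in $w$ when $\frac12\le|z|\le1$.

Choose a disc $\Delta_0\subset\{|z|<\frac12\}$ about $0$ such that $w^d-p(z)\in\mathcal B$ whenever $p$ is monic of degree $3d$ with all roots in $\Delta_0$. After an orientation-preserving change of the coordinate $z$ on $U$, we may assume that $z_1,z_2,z_3$ lie in the interior of $\Delta_0$.

### 4.1. A cyclic cover with free fundamental group

Let $N_i$ be the normal bundle of $\Sigma_i$ in $D$. Since the components of $\Sigma$ are disjoint,
$$\deg N_i=\Sigma_i\cdot\Sigma=4\int_{\Sigma_i}\omega>0.$$
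Trivialize $N_i$ over $\Sigma_i\cap U$ by the coordinate $v=z-z_i$. By (c), there is a section $\sigma_i$ of $N_i^{\otimes d}$ that equals $1$ on $\Sigma_i\cap U$ and has only nondegenerate positive zeros. It has at least one zero.

Choose disjoint thin closed tubular neighbourhoods $\nu_i$ of the $\Sigma_i$, with fibre coordinate $v$. We require that $\nu_i\cap U$ be the part over $\Sigma_i\cap U$, with $v=z-z_i$ and the standard norm there. We also require the fibres to be $\omega$-orthogonal to $\Sigma_i$ at the zeros of $\sigma_i$.

The normal bundle $N=\mathcal O(4)|_D$ of $D$ is smoothly isomorphic to $\mathcal O_D(\Sigma)$. Let $t$ be its defining section, equal to $v$ on each $\nu_i$. Define a section of $N^{\otimes d}$ by
$$s=v^d-\eta^d\chi(|v|)\,\sigma_i\quad\text{on }\nu_i,\qquad s=t^d\quad\text{elsewhere}.$$
Here $\chi$ is a cutoff equal to $1$ near $0$ and to $0$ near $\partial\nu_i$. For small $\eta>0$, all zeros of $s$ lie where $\chi=1$. By Lemma 2.1, applied to $\Sigma_i\subset D$, the section $s$ is then a defining section.

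Let
$$Z_0=\{w^d=s\}\subset N.$$
On $U$, trivialize $N$ so that $t=q(z):=\prod_i(z-z_i)$. Then $s$ depends only on $z$. The part of $Z_0$ over $U$ is therefore
$$S^1\times[-1,1]\times\Gamma,\qquad\Gamma=\{(z,w)\in\Delta\times\mathbb C:\ w^d=s(z)\}.$$

Let $\Phi_i\subset\Gamma$ be the part over the disc about $z_i$ cut out by $\nu_i$. It is a $d$-fold cyclic cover of a disc, totally branched at $d$ points. So it is connected, with $d$ boundary circles and genus $(d-1)(d-2)/2$.

The rest of $\Gamma$ consists of $d$ copies of a disc with three holes. The dual graph of this decomposition is the complete bipartite graph $K_{3,d}$. We obtain a surjection
$$\rho:\pi_1(\Gamma)\longrightarrow\Pi:=\pi_1(K_{3,d}),$$
and $\Pi$ is free of rank $2d-2$.

**Lemma 4.1.**

1. *Every loop in $\{\theta\}\times\{\pm1\}\times\Phi_i$ is null-homotopic in $Z_0\setminus\big(S^1\times(-1,1)\times\Gamma\big)$.*
2. *There is an isomorphism $\pi_1(Z_0)\cong\Pi$ under which the inclusion of $\Gamma$ induces $\rho$.*

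*Proof.* Let $E_i$ be the part of $Z_0$ over $\nu_i$. Away from the zeros of $\sigma_i$, the projection $E_i\to\Sigma_i$ is a fibre bundle with fibre $\Phi_i$.

Over a zero of $\sigma_i$, the fibre is $\{w^d=v^d\}$, a wedge of $d$ discs. This fibre is contractible, so it has a neighbourhood whose inclusion in $E_i$ is null-homotopic. The neighbourhood and the homotopy can be kept away from the part over $U$. The neighbourhood contains all nearby fibres. By (c), we can transport any loop as in (1) to such a fibre without passing over the interior of $U$. This proves (1).

Let $W=D\setminus\bigcup_i\operatorname{int}\nu_i$. The part of $Z_0$ over $W$ consists of the $d$ copies $W_\zeta=\{w=\zeta t\}$ of $W$, where $\zeta^d=1$. Each $W_\zeta$ meets each $E_i$ in a connected circle bundle over $\Sigma_i$. So $Z_0$ is a graph of spaces over $K_{3,d}$, compatibly with the decomposition of $\Gamma$. By van Kampen's theorem, it suffices to show that every vertex group maps trivially to $\pi_1(Z_0)$.

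Since $D$ is simply connected, $\pi_1(W_\zeta)$ is normally generated by meridians of the $\Sigma_i$. These are boundary circles of the $\Phi_i$, so they die in $Z_0$ by (1).

The singular fibres of $E_i$ have codimension two, so loops can be moved off them. The homotopy sequence of the remaining bundle shows that $\pi_1(E_i)$ is generated by the images of $\pi_1(\Phi_i)$ and $\pi_1(E_i\cap W_\zeta)$, for any one $\zeta$. Both die in $Z_0$. ∎

### 4.2. Twisting

Let $\mathcal A$ be the set of monic polynomials $P(z,w)$ of degree $d$ in $w$, with smooth coefficients on $\Delta$, such that:

* $P=w^d-q(z)^d$ for $|z|\ge3/4$;
* $d_zP$ is an orientation-preserving isomorphism at every multiple root.

The zero sets of these polynomials are smooth compact surfaces with a common boundary collar. So a smooth loop in $\mathcal A$ based at $w^d-s$ has a monodromy in the mapping class group of $\Gamma$ relative to its boundary. Let $\mathrm{Mon}$ be the group of these monodromies. Write $\tau_c$ for the Dehn twist about a curve $c$.

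**Proposition 4.2.** *Let $c_1,\dots,c_m$ be disjoint simple closed curves in the interior of $\Gamma$, with $\tau_{c_j}\in\mathrm{Mon}$. Suppose that for each $j$ some simple closed curve $b_j\subset\Phi_1$ meets $c_j$ transversely once and misses the other $c_l$.*

*Then, for all integers $k_1,\dots,k_m$, there is a connected symplectic hypersurface $Z\subset\mathbb P^3$ of degree $4d$ with*
$$\pi_1(Z)\cong\Pi/\langle\!\langle\rho(c_1)^{k_1},\dots,\rho(c_m)^{k_m}\rangle\!\rangle.$$

*Proof.* Choose a loop $(P_r)_{r\in[-1,1]}$ in $\mathcal A$, equal to $w^d-s$ near $r=\pm1$, with monodromy $\phi=\prod_j\tau_{c_j}^{k_j}$. Define a smooth polynomial $P$ on $N$ by
$$P=P_r(z,w)\ \text{ over }U,\qquad P=w^d-s\ \text{ elsewhere}.$$

We check the hypothesis of Lemma 2.1. Outside $U$ it holds because $s$ is a defining section. On $U$, property (a) gives
$$\omega=\kappa\,dr\wedge d\theta+\omega',\qquad\iota_{\partial_\theta}\omega'=0.$$
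At a multiple root, $\lambda=d_xP$ also vanishes on $\partial_\theta$. Hence
$$i\lambda\wedge\bar\lambda\wedge\omega=\kappa\,dr\wedge d\theta\wedge i\lambda\wedge\bar\lambda,\qquad\omega^2=2\kappa\,dr\wedge d\theta\wedge\omega'.$$
Both $i\lambda\wedge\bar\lambda$ and $\omega'$ are positive on the $z$-discs. So $\lambda$ is positive, however fast $P_r$ varies with $r$. Lemma 2.1 embeds $Z=Z_P$ in $\mathbb P^3$ as a symplectic hypersurface of degree $4d$.

Now trivialize the family $\{P_r=0\}$ over $[-1,1]$. This shows that $Z$ is obtained from $Z_0$ by removing $S^1\times[-1,1]\times\Gamma$ and regluing it. The gluing map is $\mathrm{id}\times\phi$ on one end and the identity on the rest of the boundary.

Since $\phi$ is supported in annuli about the $c_j$, this is surgery on the disjoint tori $T_j=S^1\times\{0\}\times c_j$. If $\alpha_j$ is a meridian of $T_j$, the new meridian is $\alpha_jc_j^{\pm k_j}$, with $c_j$ pushed off $T_j$ in the $r$ direction. Thus $Z$ is connected. With $Z_0^*=Z_0\setminus\bigcup_jT_j$, we have
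$$\pi_1(Z)=\pi_1(Z_0^*)/\langle\!\langle\alpha_jc_j^{\pm k_j}\rangle\!\rangle,\qquad\pi_1(Z_0)=\pi_1(Z_0^*)/\langle\!\langle\alpha_j\rangle\!\rangle.$$

The annulus $\{\theta\}\times[-1,1]\times b_j$ meets $\bigcup_lT_l$ transversely in a single point, which lies on $T_j$. Both its boundary circles are null-homotopic in $Z_0^*$, by Lemma 4.1(1). Hence $\alpha_j=1$ in $\pi_1(Z_0^*)$. Lemma 4.1(2) now gives the result. ∎

To find elements of $\mathrm{Mon}$, choose a cutoff $\beta:\Delta\to[0,1]$ equal to $1$ for $|z|\le\frac12$ and to $0$ for $|z|\ge\frac34$. For $f\in\mathcal B$ put
$$\hat f=\beta f+(1-\beta)(w^d-q^d).$$
By convexity of $\mathcal B$, all multiple roots of $\hat f$ lie over $|z|<\frac12$, where $\hat f=f$ is holomorphic. So $\hat f\in\mathcal A$ whenever $f$ lies off the discriminant of $\mathcal B$. Up to a collar, the zero sets of these $\hat f$ form the family of Milnor fibres of $f_0$.

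Take $p=\prod_i\big((z-z_i)^d-\eta^d\big)$. The quotient
$$\big(\beta p+(1-\beta)q^d\big)/s$$
is smooth on $\Delta$ and tends uniformly to $1$ as $\eta\to0$. So for small $\eta$, the straight path from $w^d-s$ to $\widehat{w^d-p}$ lies in $\mathcal A$ and does not move the branch points. We conclude:

> $(*)$ The surface $\Gamma$ is identified with a Milnor fibre of $f_0$. The group $\mathrm{Mon}$ contains the monodromy of every loop in $\mathcal B$ that is based at $w^d-p$ and avoids the discriminant.

### 4.3. Proof of Theorem B: octics

Let $d=2$. Then $\Gamma$ is a double cover of $\Delta$ with six branch points, two near each $z_i$.

Take an embedded arc in $\Delta_0$ joining a branch point near $z_1$ to one near $z_2$, and avoiding the other four. Choose it to cross the boundaries of the discs about $z_1$ and $z_2$ once each, and to miss the disc about $z_3$. Let $c\subset\Gamma$ be its preimage. Then $\rho(c)$ is an embedded 4-cycle in $K_{3,2}$, so it belongs to a free basis of $\Pi\cong\mathbb Z*\mathbb Z$.

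Moving the roots of $p$ by the half twist along this arc gives a loop in $\mathcal B$ with monodromy $\tau_c$. So $\tau_c\in\mathrm{Mon}$ by $(*)$.

Join the two branch points near $z_1$ by an arc in their disc that meets the first arc only at the common endpoint, and leaves it in a different direction. Its preimage $b\subset\Phi_1$ meets $c$ transversely once. Proposition 4.2 gives, for each $k\ge1$, a connected symplectic octic
$$Y_k^3\subset\mathbb P^3,\qquad\pi_1(Y_k^3)\cong\mathbb Z*\mathbb Z/k.\tag{2}$$

### 4.4. Proof of Theorem B: arbitrary groups

We use the following result.

**Theorem (Portilla Cuadrado–Salter [PS, Theorem B]).** *Let an isolated plane curve singularity, not of type $A$ or $D$, have Milnor fibre of genus at least $5$. A nonseparating simple closed curve in the Milnor fibre is a vanishing cycle if and only if its winding number with respect to the Hamiltonian framing is zero.*

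This applies to $f_0$ for $d\ge4$: its multiplicity is $d$, and its Milnor fibre has genus $(d-1)(3d-2)/2$. Combine it with $(*)$ and the Picard–Lefschetz formula. We obtain a framing of $\Gamma$, with winding number function $\operatorname{wn}$, such that $\tau_c\in\mathrm{Mon}$ for every nonseparating $c$ with $\operatorname{wn}(c)=0$.

We need two standard properties of winding numbers.

* If $b$ meets $c$ once, then $\operatorname{wn}(\tau_b^lc)=\operatorname{wn}(c)\pm l\operatorname{wn}(b)$, with a sign independent of $l$.
* The winding numbers of the oriented boundary circles of a pair of pants sum to $\pm1$.

Let $H$ be a group with $g$ generators and $e$ relators. If $2d-2\ge g$, then
$$H\cong\Pi/\langle\!\langle\gamma_1,\dots,\gamma_m\rangle\!\rangle,\qquad m=e+2d-2-g,$$
for suitable $\gamma_j\in\Pi$. The number $m$ grows linearly in $d$, while the genus of $\Phi_1$ grows quadratically. Choose $d\ge4$ so large that this genus is at least $2m$.

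**The curves $b_j$.** Take $m$ disjoint subsurfaces of $\Phi_1$, each of genus two with one boundary circle. By the first property and Euclid's algorithm, every one-holed torus contains a nonseparating curve of winding number zero.

In the $j$th subsurface, take two such curves in disjoint one-holed tori, and let $b_j$ be a band sum of them. It is nonseparating in that subsurface, and $\operatorname{wn}(b_j)=\pm1$ by the second property. Choose a simple closed curve $a_j$ in the same subsurface meeting $b_j$ once.

**The curves $c_j$.** Cut $\Gamma$ along the $b_j$ and cap the cuts with $2m$ discs. Call the resulting connected surface $\bar\Gamma$. The $a_j$ become disjoint arcs, each joining a pair of caps.

Represent $\rho$ by a map $\Gamma\to K_{3,d}$ that sends $\Phi_1$ to a vertex. It induces a map $\bar\Gamma\to K_{3,d}$, constant on the caps and still surjective on $\pi_1$. Every arc between caps thus determines an element of $\Pi$. For the arcs $a_j$ this element is trivial.

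For $j=1,\dots,m$ in turn, drag one cap of the $j$th pair around a loop in $\bar\Gamma$ that represents $\gamma_j$ and avoids the other caps. Do this by an ambient isotopy that fixes the other caps and returns the moving cap to itself pointwise. The arcs remain embedded and disjoint. The element of the $j$th arc becomes $\gamma_j^{\pm1}$. The other arcs move by homotopies relative to their endpoints, so their elements do not change.

Remove the caps and reglue. We obtain disjoint simple closed curves $c_j\subset\Gamma$, with $\rho(c_j)$ conjugate to $\gamma_j^{\pm1}$. The curve $c_j$ meets $b_j$ once and misses every other $b_l$. In particular it is nonseparating.

Finally, apply to each $c_j$ the power of $\tau_{b_j}$ that makes its winding number zero. This preserves all the properties just listed. Proposition 4.2 with every $k_j=1$ gives a symplectic hypersurface with fundamental group $H$. Theorem B is proved. ∎

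## 5. Higher dimensions

### 5.1. The cyclic cover of the complement

Let $Y\subset\mathbb P^n$ be a connected symplectic octic. Regard a defining section of $\mathcal O(8)$ as a continuous function $f:\mathbb C^{n+1}\to\mathbb C$ with $f(\zeta x)=\zeta^8f(x)$ for all $\zeta\in\mathbb C$. Put
$$F(Y)=f^{-1}(1).$$
The group $\mu_8$ of eighth roots of unity acts freely on $F(Y)$, with quotient $\mathbb P^n\setminus Y$.

The homology sequence of the pair $(\mathbb P^n,\mathbb P^n\setminus Y)$ shows that $H_1(\mathbb P^n\setminus Y;\mathbb Z)=\mathbb Z/8$, generated by a meridian. The meridian has monodromy $e^{-2\pi i/8}$. Therefore $F(Y)$ is the universal abelian cover of the complement. It is connected, and as a $\mu_8$-space it does not depend on $f$. The same holds if the section is only continuous away from a neighbourhood of $Y$.

Apply Lemma 2.1 to the hyperplane $\mathbb P^n\subset\mathbb P^{n+1}$, using the tubular neighbourhood $\mathbb P^{n+1}\setminus\{[0:\dots:0:1]\}$. After multiplying $f$ by a small positive constant, we find that
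$$Y'=\{[x:y]:\ y^8=f(x)\}\subset\mathbb P^{n+1}$$
is a symplectic octic. It is connected, being a cyclic cover of $\mathbb P^n$ totally branched along $Y$.

Let $I=\ker(\mathbb Z[\mu_8]\to\mathbb Z)$ be the augmentation ideal.

**Lemma 5.1.** *The space $F(Y')$ is simply connected. For $j\ge1$ there is an isomorphism of $\mu_8$-modules*
$$H_{j+1}(F(Y'))\cong H_j(F(Y))\otimes I,$$
*with the diagonal action on the right.*

*Proof.* Write $F=F(Y)$. We have $F(Y')=\{(x,y):f(x)=y^8-1\}$. Cover it by the invariant open sets
$$O_0=\{\operatorname{Re}y^8<1\},\qquad O_1=\{\operatorname{Re}y^8>0\}.$$

Choose a branch of the eighth root on the left half-plane. The map $(x,y)\mapsto((y^8-1)^{-1/8}x,y)$ identifies $O_0$ equivariantly with $F\times\{y:\operatorname{Re}y^8<1\}$. The second factor is star-shaped, so $O_0\simeq F$.

The same map shows that $O_0\cap O_1\simeq F\times\mu_8$, and that its inclusion in $O_0$ is the projection.

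The set $O_1$ consists of eight copies of $\{x:\operatorname{Re}f(x)>-1\}$. This set is star-shaped, by homogeneity of $f$.

So $F(Y')$ is homotopy equivalent to eight cones on $F$ glued along their bases. Since $F$ is connected, this is simply connected. For $j\ge1$, Mayer–Vietoris gives the equivariant exact sequence
$$0\to H_{j+1}(F(Y'))\to H_j(F)\otimes\mathbb Z[\mu_8]\to H_j(F)\to0.$$
The last map is the augmentation, and its kernel is $H_j(F)\otimes I$. ∎

### 5.2. The double cover

A neighbourhood of the zero section of $\mathcal O(4)\to\mathbb P^n$ has a symplectic form that extends the Fubini–Study form, with fibres orthogonal to the zero section [TMZ, §2.2]. Lemma 2.1 therefore makes
$$X(Y)=\{w^2=f\}\subset\mathcal O(4)$$
a closed symplectic manifold. It is the double cover of $\mathbb P^n$ branched along $Y$. Writing $h$ also for the pullback of the hyperplane class, (1) gives
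$$[\omega]=h,\qquad c(X(Y))=\frac{(1+h)^{n+1}(1+4h)}{1+8h},\qquad\int_{X(Y)}h^n=2.\tag{3}$$
In particular $c_1=(n-3)[\omega]$.

Let $R=\mathbb Z[\frac12]$. For an $R[\mu_8]$-module $L$, let $L^\pm$ be the direct summand on which a generator of $\mu_8$ acts by $\pm1$.

**Lemma 5.2.** *With coefficients in $R$,*
$$H^i(Y)\cong H^i(\mathbb P^n)\oplus H_{2n-1-i}(F(Y))^+\qquad(i\le2n-2),\tag{4}$$
$$H^i(X(Y))\cong H^i(\mathbb P^n)\oplus H_{2n-i}(F(Y))^-.\tag{5}$$
*If $F(Y)$ is simply connected, then so is $X(Y)$.*

*Proof.* Transfer and Lefschetz duality give
$$H_j(F(Y))^+\cong H_j(\mathbb P^n\setminus Y)\cong H^{2n-j}(\mathbb P^n,Y).$$
The restriction $H^i(\mathbb P^n)\to H^i(Y)$ is split injective for $i<2n$, because $\int_Yh^{n-1}=8$ is invertible in $R$. The sequence of the pair gives (4).

Write $X=X(Y)$ and identify the ramification locus with $Y$. Split $H^*(X)$ under the covering involution. The invariant part is $H^*(\mathbb P^n)$. The involution fixes $Y$ and preserves orientation, so the anti-invariant part of $H^i(X)$ equals that of
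$$H^i(X,Y)\cong H_{2n-i}(X\setminus Y).$$
Now $X\setminus Y=F(Y)/\mu_4$, and a generator of $\mu_8$ induces the involution. This gives (5).

If $F(Y)$ is simply connected, then $\pi_1(\mathbb P^n\setminus Y)=\mathbb Z/8$ is generated by a meridian. The square of this meridian generates $\pi_1(X\setminus Y)$. It is a meridian of $Y$ in $X$, so $\pi_1(X)=1$. ∎

### 5.3. Proofs of Theorems C and A

Let $k$ be odd. Starting from the octic $Y^3_k$ of (2), define
$$Y_k^{n+1}=(Y_k^n)'\subset\mathbb P^{n+1},\qquad F_k^n=F(Y_k^n),\qquad X_k^n=X(Y_k^n).$$
By Lemma 5.1, for $j\ge1$,
$$H_{j+n-3}(F_k^n)\cong H_j(F_k^3)\otimes I^{\otimes(n-3)}.\tag{6}$$
All these groups are finitely generated. We record three facts about $F^3_k$.

* **(i)** $H_4(F_k^3;R)^+\cong R$.
* **(ii)** $H_3(F_k^3;R)^+$ has an element of order $k$.
* **(iii)** $H_j(F^3_k;\mathbb Q)=0$ for $j\ge5$.

Facts (i) and (ii) follow from (4) and universal coefficients, since $H_1(Y^3_k;\mathbb Z)=\mathbb Z\oplus\mathbb Z/k$.

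For (iii), connectedness of $Y^3_k$ gives, for $j\ge5$,
$$H_j(\mathbb P^3\setminus Y^3_k;\mathbb F_2)\cong H^{6-j}(\mathbb P^3,Y_k^3;\mathbb F_2)=0.$$
The module $\mathbb F_2[\mu_8]$ is an iterated extension of trivial modules. Hence $H_j(F_k^3;\mathbb F_2)=0$ for $j\ge5$, and (iii) follows.

The representation $I\otimes\mathbb C$ is the sum of the seven nontrivial characters of $\mu_8$. So the free $R$-module $(I^{\otimes m}\otimes R)^-$ is nonzero for $m\ge1$, and $(I^{\otimes m}\otimes R)^+$ is nonzero for $m\ne1$. By (ii) and (6),
$$H_n(F_k^n;R)^-\ \text{ has an element of order }k\text{ if }n\ge4,\tag{7}$$
$$H_n(F_k^n;R)^+\ \text{ has an element of order }k\text{ if }n\ne4.\tag{8}$$

A finitely generated abelian group has torsion at only finitely many primes. So if a family of finite complexes has torsion of order $k$ in its $k$th member, a sufficiently sparse sequence of primes $k$ gives pairwise homotopy inequivalent spaces.

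**Proof of Theorem C.** Fix $n\ge3$. The space $F_k^n$ is the universal abelian cover of $\mathbb P^n\setminus Y^n_k$, and it has torsion of order $k$ in homology by (7) and (8). So infinitely many of the complements are pairwise homotopy inequivalent. The corresponding hypersurfaces are pairwise non-isotopic.

By (i) and (6), $H_{n+1}(F_k^n;\mathbb Q)\ne0$. For a complex hypersurface, the corresponding cover is a smooth affine variety of dimension $n$, whose homology vanishes above degree $n$. So no $Y_k^n$ is isotopic to a complex hypersurface.

For $n\neq4$, (4) and (8) give an element of order $k$ in $H^{n-1}(Y_k^n;\mathbb Z)$. This proves the last assertion. ∎

**Proof of Theorem A.** Let $n\ge4$. By Lemmas 5.1 and 5.2, $X_k^n$ is simply connected. Formula (3) gives the assertions about $[\omega]$, $c_1$ and the Chern numbers.

By (6) and (iii),
$$H_{2n-2}(F_k^n;\mathbb Q)\cong H_{n+1}(F_k^3;\mathbb Q)\otimes I^{\otimes(n-3)}=0.$$
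So $b_2(X^n_k)=1$ by (5). This proves (1). Part (2) follows from (5) and (7).

For (3), let $e_\zeta$ be the dimension of the $\zeta$-eigenspace of a generator of $\mu_8$ on $H_4(F_k^3;\mathbb C)$. By (5) and (6),
$$b_3(X_k^4)=\dim\big(H_4(F_k^3;\mathbb C)\otimes I\big)^-=\sum_{\zeta^8=1,\ \zeta\ne-1}e_\zeta.$$
By (i), $e_1=1$. The representation is real, so $e_\zeta=e_{\bar\zeta}$, and the other six terms occur in equal pairs. Hence $b_3(X^4_k)$ is odd.

Finally, give $X_k^4\times\mathbb P^{n-4}$ the product symplectic form, scaled so that $[\omega]=c_1$ on each factor. This manifold is simply connected and monotone, of real dimension $2n$. Its third Betti number is $b_3(X_k^4)$, which is odd, so it is not homotopy equivalent to a compact Kähler manifold. Its cohomology has an element of order $k$, so infinitely many homotopy types occur. ∎
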